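# Quasi-Polynomial Hitting Sets for Dense Integer Programs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subseteq\{0,1\}^n$ be the solution set of $m$ linear inequalities with arbitrary real coefficients, and suppose that $|X|\ge\varepsilon 2^n$. We construct a list of binary vectors, depending only on $n$, $m$ and $\varepsilon$, that meets every such $X$. Its length and the time to compute it are $\exp(\log^{O(1)}(nm/\varepsilon))$. In the earlier constructions we know of, the exponent is polynomial in $m$ or in $1/\varepsilon$. In particular, a binary program of polynomial size that is satisfied by an inverse polynomial fraction of all points can be solved for feasibility in deterministic quasi-polynomial time. The proof uses a distributional midpoint argument that loosely resembles the one behind hiding sets.

## 1 Introduction

Finding a point of a set
$$X=\{x\in\{0,1\}^n:\ \langle a_j,x\rangle\le\beta_j\ \ \forall\,j\in[m]\}$$
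is NP-hard in general. Random sampling finds one quickly if the *density* $|X|/2^n$ is at least some moderate $\varepsilon$. Indeed, there are only $2^{O(n^2m)}$ such sets, so $O(n^2m/\varepsilon)$ random points are likely to meet all those of density at least $\varepsilon$. Let us call a list with this property an *$(n,m,\varepsilon)$-hitting set*. The problem is to construct a short one deterministically.

For a single inequality, Rabani and Shpilka [14] achieved polynomial size. For systems, the best bounds we are aware of come from pseudorandom generators, which even approximate the density. The generator of Gopalan, O'Donnell, Wu and Zuckerman [3] gives size $\exp(m\log^{O(1)}(nm/\varepsilon))$. Following work on restricted coefficients [5, 16], O'Donnell, Servedio and Tan [12] obtained size $n^{\mathrm{poly}(\log m,\,1/\varepsilon)}$; see [13] for recent work on thresholds of halfspaces. For small densities, Kabanets et al. [8] reached $\exp(n^{1/2}m^{1/4}\log^{O(1)}(n/\varepsilon))$.

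Thus, already for $m=n$ and $\varepsilon=1/n$, all these bounds are $\exp(n^{\Omega(1)})$. They leave open whether the exponent can be polylogarithmic in $m$ and $1/\varepsilon$ simultaneously, as it is for systems of clauses [1]. We show that it can be for hitting sets (Theorem 1). We do not obtain a pseudorandom generator with these parameters.

A hitting set $S$ amounts to a lower bound: every set of density at least $\varepsilon$ that misses $S$ needs more than $m$ inequalities. Kaibel and Weltge [9], extending an argument of Jeroslow [7], prove such bounds for individual sets by means of *hiding sets*. These are sets of infeasible points any two of which span a segment that meets the convex hull of the feasible ones. Their method rests on the fact that an inequality which treats both ends of a segment alike must treat its midpoint in the same way.

We use a similar elementary fact: an inequality violated at $y$ is violated at $y+\xi$ or at $y-\xi$. Three such points never lie in the cube unless $\xi=0$. Nevertheless, we show that the conclusion holds in distribution for a random perturbation $\xi$, even one that has to preserve given linear equations. This allows us to add equations until the system has many solutions with slack.

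Section 2 collects two preliminary tools. In Section 3 we construct the list and show that it hits systems with slack. Section 4 contains the main argument, which creates slack in any dense system. Section 5 lists open questions.

## 2 Basic Observations

We translate the cube to $C=\{-\frac12,\frac12\}^n$. We write $|\cdot|$ for the Euclidean norm, $\|t\|$ for the distance from $t\in\mathbb R$ to $\mathbb Z$, and $e(t)=e^{2\pi it}$. For $I\subseteq[n]$, we regard $\mathbb R^I$ as a subspace of $\mathbb R^n$.

For a rational subspace $E\subseteq\mathbb R^I$, let $\Pi$ be the orthogonal projection onto $E$ and let $M=E\cap\mathbb Z^I$. Let $\det E\ge1$ be the determinant of the lattice $M$, with $\det\{0\}=1$. For $\xi\in\mathbb Z^I$ and $v\in\Pi\mathbb Z^I$, orthogonality of characters gives
$$\mathbf 1[\Pi\xi=v]=\mathbb E_{\theta\in E/M}\ e(\langle\theta,\xi-v\rangle).\tag{1}$$
A *fiber* is a nonempty subset of $C$ obtained by prescribing the value of such a projection $\Pi$.

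### 2.1 Few Small Vectors Suffice

Call an inequality *$\ell$-simple* if its normal is a real linear combination of at most $\ell$ vectors from $\{0,\pm1\}^n$, which we call its *generators*. The next proof uses dissociated sets, as in inverse Littlewood–Offord theory [17].

**Proposition 1.** *Every inequality can be replaced by an $\ell$-simple one that admits no new point of $C$ and loses a set of density at most $n2^{-\ell}$.*

*Proof.* Let the inequality be $\langle a,x\rangle\le\beta$. We may assume $n\ge\ell$. For $T\subseteq[n]$, let $\delta(T)$ be the least distance between the $a$-sums of two distinct subsets of $T$, with $\delta(\emptyset)=\infty$. Put $\delta=\max_{|T|=\ell}\delta(T)$.

Choose an inclusion-maximal $T$ with $\delta(T)>\delta$. Then $|T|<\ell$. By maximality, each $a_i$ is within $\delta$ of a $\{0,\pm1\}$-combination $a_i'$ of the numbers $a_k$, $k\in T$. Hence $\langle a',x\rangle\le\beta-n\delta/2$ is $\ell$-simple and implies the given inequality on $C$.

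Every lost point satisfies $\beta-n\delta<\langle a,x\rangle\le\beta$. If we fix the coordinates outside an $\ell$-set attaining $\delta$, at most $n$ of the $2^\ell$ completions do so. ∎

### 2.2 Equations and Clauses Are Cheap

We need two published results.

* Gopalan, Kane and Meka [2] construct, in time $\exp(\log^{O(1)}(n/\delta))$, a multiset in $C$ on which every function $\prod_ig_i(x_i)$ with complex $|g_i|\le1$ has the same mean as on $C$, up to an error of $\delta$.
* By Bazzi's theorem [1, 15], every conjunction $g$ of $s$ clauses admits polynomials $p_-\le g\le p_+$ on $C$ of degree $O(\log^2(s/\delta))$ with $\mathbb E_C(p_+-p_-)\le\delta$.

**Proposition 2.** *Let $N$ be a sufficiently large integer with $m,n\le e^N$. In time $\exp(N^{O(1)})$ one can construct a multiset $\mathcal D$ in $C$ with the following property. If $g$ is the product of the indicator of a fiber and at most $m+1$ functions $C\to[0,1]$, each depending on at most $2N$ coordinates, then $|\mathbb E_{\mathcal D}\,g-\mathbb E_C\,g|\le e^{-N}$.*

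*Proof.* Round each factor at an independent uniform threshold. This writes $g$ as an average of functions $\mathbf 1_L\,g'$, where $L$ is the fiber and $g'$ is a conjunction of at most $(m+1)4^N$ clauses.

Take $p_\pm$ for $g'$ with $\delta=e^{-N}/2$. Then $\mathbf 1_Lp_-\le\mathbf 1_Lg'\le\mathbf 1_Lp_+$. The polynomials have degree $O(N^2)$ and satisfy $\mathbb E_C|p_\pm|\le2$. So their Fourier coefficients have absolute sum $\exp(O(N^3))$. By (1), $\mathbf 1_L$ times a parity function is an average of functions $\prod_i g_i(x_i)$ as above. The multiset from [2] with error $\exp(-N^4)$ therefore works. ∎

## 3 Warm-Up: Systems With Slack

The following construction uses the hashing scheme of Meka and Zuckerman [11]. Expanding the small coefficients by Taylor's formula while treating the large ones as clauses is an idea from [12]. Here the slack allows us to make the Taylor error relative instead of additive.

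**Proposition 3.** *Let $B$ be a sufficiently large integer with $m,n\le e^B$. In time $\exp(B^{O(1)})$ one can construct a set $S\subseteq C$ with the following property. Let $L$ be a fiber, let $f_j\in\mathbb R^n$ have at most $B$ nonzero entries, and let $|r_j|\le1$. If*
$$\{x\in L:\ \langle f_j+r_j,x\rangle\le\beta_j-1/B\ \ \forall\,j\in[m]\}$$
*has density at least $e^{-B}$ in $C$, then some $x\in S\cap L$ satisfies $\langle f_j+r_j,x\rangle\le\beta_j$ for all $j$.*

*Proof.* Let $N\in[B^{32},2B^{32}]$ be a power of two, and take $\mathcal D$ from Proposition 2. The set $S$ consists of all points with $x_i=\xi^{\varphi(i)}_i$, where $\xi^1,\dots,\xi^N\in\mathcal D$ and $\varphi:[n]\to[N]$ ranges over the standard $3B$-wise independent family given by polynomials over a finite field.

*Choosing $\varphi$.* Move all entries of $r_j$ of absolute value above $N^{-1/2}$ into $f_j$. Then $f_j$ has at most $2N$ nonzero entries. For a bucket $T=\varphi^{-1}(b)$, the variable $N\sum_{i\in T}r_{ji}^2$ has summands in $[0,1]$ and mean at most $1$. Its $3B$-th moment is thus at most $(3B)^{3B}$, so it exceeds $9B$ with probability at most $3^{-3B}$. Fix $\varphi$ such that this happens for no $j$ and $b$.

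*A smooth indicator.* Let $\psi(t)=\ln(1+e^t)$ and
$$t_j(x)=6B^2\big(\langle f_j+r_j,x\rangle-\beta_j\big)+3B,\qquad F(x)=\mathbf 1_L(x)\prod_je^{-\psi(t_j(x))}.$$
We have $F\ge1/2$ on the set in the statement, so $\mathbb E_CF\ge e^{-B}/2$. We also have $F\le e^{-3B}$ at every point that lies outside $L$ or violates an inequality. We now replace uniform bits by samples from $\mathcal D$, one bucket at a time.

*One bucket.* Fix all coordinates outside a bucket $T$, and put
$$\Delta_j=6B^2\sum_{i\in T}r_{ji}x_i,\qquad \Lambda(s)=\sum_j\psi(t_j-\Delta_j+s\Delta_j),\qquad G=e^{-\Lambda}.$$
Then $F=\mathbf 1_LG(1)$. Let $Q=G(0)+G'(0)+G''(0)/2$.

Each $t_j-\Delta_j$ depends on at most $2N$ coordinates in $T$. The first two derivatives of $e^{-\psi}$ take values in $[-1,1]$. Expanding the $\Delta_j$ and splitting signed factors into positive and negative parts, we write $\mathbf 1_LQ$ as a linear combination of functions as in Proposition 2. The absolute sum of the coefficients is $O(m^2B^4n)\le e^{4B}$. So the two means of $\mathbf 1_LQ$ differ by at most $e^{-2B}$.

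For both distributions and every vector $r$, we have $\mathbb E\langle r,x\rangle^{6B}\le2(3B)^{3B}|r|^{6B}$. For the uniform distribution this follows from Khintchine's inequality, even without the factor $2$. Passing to $\mathcal D$ adds at most $2e^{-N}n^{3B}|r|^{6B}$. By Markov's inequality, except with probability $e^{-4B}$,
$$|\Delta_j|\le\delta:=B^4/\sqrt N\quad\text{for all }j.$$

The first three derivatives of $\psi$ are bounded in absolute value by $\psi$. On the above event, therefore, $|\Lambda^{(k)}|\le\delta^k\Lambda$ for $k\le3$, and
$$|G'''|=O\big(\delta^3(1+\Lambda)^3e^{-\Lambda}\big).$$
Distinguishing whether $\Lambda(1)\le8B$ or not, we obtain
$$|G(1)-Q|\le O(\delta^3B^3)\,G(1)+e^{-3B}.$$
Off the event, the same derivative bounds give $|G(1)-Q|=O(1+\max_j\Delta_j^2)\le e^{2B}$.

Since $\delta^3B^3=o(1/N)$, the means $A,A'$ of $F$ before and after one replacement satisfy
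$$|A-A'|\le o(1/N)(A+A')+5e^{-2B}.$$
After $N$ replacements the mean is at least $e^{-B}/4>e^{-3B}$, and the distribution is supported on $S$. ∎

## 4 Creating Slack

A dense system need not have any slack. It may contain equations, further equations that appear only modulo the first ones, and so on. We now find a fiber on which Proposition 3 applies.

Let $K\ge\ln(nm/\varepsilon)$ be an integer exceeding a suitable absolute constant. All asymptotic notation refers to $K\to\infty$ and is uniform in the other data. By Proposition 1, we may assume that all inequalities are $2K$-simple and that their solution set $X\subseteq C$ has density at least $e^{-K}/2$. Put
$$H=K^4,\qquad q_0=H^{-32},\qquad R=H^{20},\qquad\eta=H^{-58}.$$

### 4.1 Regular Subspaces

**Definition 1.** A rational subspace $E\subseteq\mathbb R^I$ is *$\alpha$-flat* if $u_i^2\le\alpha|u|^2$ for all $u\in E$ and $i\in I$. It is *regular* if it is $\eta$-flat and every $\theta\in E$ with $\operatorname{dist}(\theta,M)\ge2R$ satisfies $\operatorname{dist}(\theta,\mathbb Z^I)\ge R$.

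Consider the restriction $\pi:E\to E|_{I'}$ to a set $I'\subseteq I$, and let $E_0$ be its kernel. Then
$$\det(E|_{I'})=\frac{\det E}{\det E_0}\cdot\frac{\kappa}{\iota}.\tag{2}$$
Here $\kappa\le1$ is the Jacobian of the contraction $\pi$ on $E\cap E_0^\perp$, and $\iota$ is the index of $\pi(M)$ in the lattice of integer points of $E|_{I'}$.

Deleting a coordinate that violates $\alpha$-flatness either lowers the dimension or has $\kappa\le\sqrt{1-\alpha}$. Determinants are at least $1$, so
$$E\text{ becomes }\alpha\text{-flat after at most }\dim E+\tfrac2\alpha\ln\det E\text{ deletions.}\tag{3}$$

**Lemma 1.** *To every sequence $J$ of at most $4K$ indices from $[m]$ one can assign a set $I_J\subseteq[n]$ and a regular subspace $E_J\subseteq\mathbb R^{I_J}$ as follows. The empty sequence receives $[n]$ and $\{0\}$. If $J'=(J,j)$, then $I_{J'}\subseteq I_J$, and $E_{J'}$ contains the restrictions of $E_J$ and $a_j$ to $I_{J'}$. Moreover,*
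$$\dim E_J=O(K^3),\qquad\ln\det E_J=O(K^3\ln K),\qquad n-|I_J|\le H^{60}.$$

*Proof.* We use the potential $\Psi(E)=\ln\det E-\dim E\cdot\ln(2R)$.

Let $E$ be $\eta$-flat of dimension $d$. A basis matrix of $M$ has a nonzero integer $d\times d$ minor. Since $|\Pi e_i|\le\sqrt\eta$ for all unit vectors $e_i$, Hadamard's inequality gives $\det E\ge\eta^{-d/2}$. Hence $\Psi(E)\ge d\ln2$. This also applies to the kernel $E_0$ of any restriction, and (2) yields
$$\Psi(E|_{I'})\le\Psi(E)-\dim E_0\cdot\ln2+\ln(\kappa/\iota).\tag{4}$$

To *adjoin* $z\in\mathbb Z^I$ means to pass to $E+\mathbb Rz$ and then delete coordinates as in (3), until we reach an $\eta$-flat space $E'\subseteq\mathbb R^{I'}$. Either $E'=E|_{I'}$, or
$$\Psi(E')\le\Psi(E|_{I'})+\ln\frac{\operatorname{dist}(z,E)}{2R}.\tag{5}$$
Thus adjoining a $\{0,\pm1\}$-vector raises $\Psi$ by at most $K$.

Suppose that $E$ is $\eta$-flat but not regular. Take $\theta\in E$ and $z\in\mathbb Z^I$ with $\operatorname{dist}(\theta,M)\ge2R$ and $|\theta-z|<R$. We claim that adjoining $z$ lowers $\Psi$ by at least $\ln2$. By (4) and (5), this holds unless $\pi$ maps $E$ bijectively onto $E'$. In that case, let $u\in E$ agree with $z$ on $I'$. If $u\notin M$, then $\iota\ge2$. If $u\in M$, then $\pi$ shortens $\theta-u$ by a factor of at least $2$, so $\kappa\le1/2$. The claim follows from (4).

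To pass from $J$ to $(J,j)$, adjoin the restricted generators of $a_j$. Then adjoin vectors as in the claim until the space is regular.

Along a whole sequence, at most $8K^2$ generators are adjoined. So $\Psi$ stays in $[0,8K^3]$, and there are $O(K^3)$ steps in total. This gives the bounds on the dimension and the determinant. By (3), each step deletes at most $H/\eta$ coordinates, so at most $H^2/\eta=H^{60}$ are deleted altogether. ∎

### 4.2 Probabilities of Fibers

Throughout this subsection, $(I,E)$ is a pair from Lemma 1 and $d=\dim E$. Note that $d$ and $\ln\det E$ are $o(H)$. Put
$$Z(\sigma^2)=(2\pi\sigma^2)^{-d/2}/\det E.$$
Call $\theta\in E/M$ *far* if $\operatorname{dist}(\theta,M)\ge2R$. The following local limit theorem is proved by the Fourier method, in the manner of [10].

**Lemma 2.** *Let $\xi_i$, $i\in I$, be independent, where $\xi_i$ equals a fixed sign with probability $p_i\le1/4$ and is $0$ otherwise. Let $\mu=\Pi\,\mathbb E\xi$ and $q_0/H^2\le\sigma^2\le q_0$. Suppose that*

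(a) $\big|\sum_ip_i(1-p_i)u_i^2-\sigma^2\big|\le H^{-9}\sigma^2$ *for all unit vectors $u\in E$, and*

(b) $\mathbb E_{\theta\in E/M}\,\mathbf 1[\theta\text{ far}]\exp(-\sum_ip_i\|\theta_i\|^2)\le e^{-H}$.

*Then $\Pr[\Pi\xi=v]\le(1+o(1))Z(\sigma^2)$ for all $v$. For $v\in\Pi\mathbb Z^I$ with $|v-\mu|^2\le H^3\sigma^2$, we have*
$$\Pr[\Pi\xi=v]=(1+o(1))\,Z(\sigma^2)\,e^{-|v-\mu|^2/(2\sigma^2)}.$$

*Proof.* For any $\lambda\in E$, identity (1) shows that the probability is the average over $\theta\in E/M$ of $\mathbb E\exp\langle\zeta,\xi-v\rangle$. Here $\zeta=\lambda+2\pi i\theta$, and the pairing is bilinear. Take $\lambda=(v-\mu)/\sigma^2$, so that $|\lambda|\le R$.

Nonzero vectors of $M$ have length at least $\eta^{-1/2}>4R$. So the points that are not far form an embedded ball $|\theta|<2R$. On this ball, $|\zeta|=O(R)$ and $|\zeta_i|=O(H^{-9})$. Taylor's formula gives
$$\ln\mathbb Ee^{\langle\zeta,\xi\rangle}=\langle\zeta,\mu\rangle+\tfrac12\sum_ip_i(1-p_i)\zeta_i^2+O\Big(\sum_ip_i|\zeta_i|^3\Big).$$
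By (a), this equals $\langle\zeta,\mu\rangle+\sigma^2\langle\zeta,\zeta\rangle/2$ up to an error of $O(H^{-9}\sigma^2R^2)=o(1)$. The integrand is therefore
$$(1+o(1))\exp\big(-\sigma^2|\lambda|^2/2-2\pi^2\sigma^2|\theta|^2\big).$$
As $\sigma^2R^2\ge H^6$ and $d\le H$, the ball contributes the asserted value.

For far $\theta$, we use
$$|1-p+p\,e(t)|\le\exp(-8p(1-p)\|t\|^2)\tag{6}$$
with the probabilities tilted by $\lambda$, which are $(1+o(1))p_i$. The modulus of the integrand is at most its value at $\theta=0$ times $\exp(-\sum_ip_i\|\theta_i\|^2)$. By (b) and $Z(\sigma^2)\ge1/\det E=e^{-o(H)}$, this part is negligible.

The upper bound for all $v$ follows by taking $\lambda=0$ and integrating absolute values. ∎

For $y\in C$ and $q\in[q_0/2,q_0]$, the *$q$-perturbation of $y$ on $I$* is the point $x=y+\xi$ obtained by flipping each coordinate in $I$ independently with probability $q$. Lemma 2 applies to it with $\sigma^2=q(1-q)$ and $\mu=-2q\Pi y$, since (a) is exact and (b) follows from regularity. Abbreviate $Z=Z(q(1-q))$.

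Call $y$ *balanced* for $E$ if $|\Pi y|\le H^2$. The unit sphere of $E$ has a $\frac12$-net of size $5^d$. By Hoeffding's inequality, the unbalanced points thus have density $e^{-\Omega(H^4)}$. For balanced $y$, we have
$$\Pr[\Pi\xi=v]=(1+o(1))\,Z\,e^{-|v|^2/(2q(1-q))}\quad\text{for } v\in\Pi\mathbb Z^I,\ |v|^2\le qH,\tag{7}$$
$$\Pr\big[|\Pi\xi|^2>qH\big]\le e^{-\Omega(H)}.\tag{8}$$
Here (7) is Lemma 2 with $|\mu|\le2qH^2$. For (8), apply Bernstein's inequality on the same net. For a unit vector $u\in E$, the sum $\langle u,\xi\rangle$ has mean $o(\sqrt q)$, variance at most $q$, and terms bounded by $\sqrt\eta$.

### 4.3 Midpoints in Distribution

Fix $J$ and write $(I,E)=(I_J,E_J)$. We first specify how much slack inequality $j$ should have.

Add the generators of $a_j$, restricted to $I$, to the space $E$. By (3), the resulting space becomes $H^{-38}$-flat on a set $I^\circ\subseteq I$ with $|I\setminus I^\circ|\le H^{39}$. Let $r_j\in\mathbb R^{I^\circ}$ be the component of $a_j|_{I^\circ}$ orthogonal to $E|_{I^\circ}$. Then
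$$a_j=u_j+f_j+r_j,\qquad u_j\in E,\qquad f_j|_{I^\circ}=0,\qquad\max_i|r_{ji}|\le H^{-19}|r_j|.\tag{9}$$

**Definition 2.** Inequality $j$ is *critical* at $y\in C$, with respect to $J$, if $\langle a_j,y\rangle>\beta_j-H^{-18}|r_j|$.

The next lemma is our midpoint argument.

**Lemma 3.** *Let $J$ have length less than $4K$, let $j\in[m]$ and let $q\in[q_0/2,q_0]$. The following holds for all $y$ outside a set of density $e^{-\Omega(H^4)}$. If $j$ is critical at $y$, then the $q$-perturbation $x$ of $y$ on $I$ satisfies*
$$\Pr\big[\langle a_j,x\rangle\le\beta_j\ \big|\ \Pi x=\Pi y\big]\le2/3.$$

*Proof.* We drop the index $j$ from $a_j,f_j,r_j$. Let $I',E',\Pi'$ belong to $(J,j)$, and put $F=I\setminus I'$. Define
$$g(y)=\Pr[\Pi\xi=0,\ \langle a,\xi\rangle\ge0].$$
We first show that $g(y)\ge0.4Z$ for almost all $y$.

Fix the coordinates of $y$ outside $F$ such that $y$ is balanced for $E'$, and such that all but a $1/H$ fraction of the choices of $y|_F$ make $y$ balanced for $E$. This excludes a set of density $e^{-\Omega(H^4)}$.

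By Lemma 1, both $\Pi\xi$ and $\langle a,\xi\rangle$ are linear functions of the pair $(\xi|_F,\Pi'\xi)$. If $y|_F$ is uniformly random, the two components are independent and the first is symmetric. By (7) and (8) for $E'$, the second is symmetric up to a factor $1+o(1)$ and an event of probability $e^{-\Omega(H)}=o(Z)$. Negating the pair preserves $\Pi\xi=0$ and negates $\langle a,\xi\rangle$. Hence $g$ has mean at least $(1/2-o(1))Z$.

Changing $y_i$ affects $\xi$ only if coordinate $i$ is flipped. For every $y$, the upper bound in Lemma 2 gives
$$\Pr[\xi_i\ne0,\ \Pi\xi=0]\le\frac q{1-q}\max_v\Pr[\Pi\xi=v]\le2qZ.$$
So $g$ changes by at most $2qZ$. By McDiarmid's inequality, $g\ge0.4Z$ fails with probability at most $\exp(-\Omega(q^{-2}H^{-60}))=e^{-\Omega(H^4)}$.

Let $\tau=H^{-18}|r|$. If $\tau>0$, we claim that
$$\Pr[\Pi\xi=0,\ |\langle a,\xi\rangle|\le\tau]=o(Z).\tag{10}$$
We use the Fourier estimate familiar from [4]. The Fejér kernel
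$$4\tau\int_{|t|\le1/(4\tau)}(1-4\tau|t|)\,e(ts)\,dt$$
is nonnegative, and it is at least $0.8$ for $|s|\le\tau$. So the probability in (10) is at most $5\tau\int_{|t|\le1/\tau}|\chi(t)|\,dt$, where
$$\chi(t)=\mathbb E\,\mathbf 1[\Pi\xi=0]\,e(t\langle f+r,\xi\rangle).$$
Since $|\chi|\le2Z$, the range $|t||r|\le H^{17}$ contributes $O(Z/H)$.

For $H^{17}\le|t||r|\le H^{18}$, (1) and (6) give
$$|\chi(t)|\le\mathbb E_{\theta\in E/M}\exp\Big(-q\sum_{i\in I^\circ}\|\theta_i+tr_i\|^2\Big).$$
If $\theta$ is far, the sum is at least $(R-H^{39/2}-H^{18})^2\ge R^2/4$. Otherwise we may take $|\theta|<2R$, and then $|\theta_i+tr_i|<1/2$ for all $i$. As $r$ is orthogonal to $E|_{I^\circ}$, the sum is then at least $t^2|r|^2\ge H^{34}$. Thus $|\chi(t)|\le e^{-H^2/2}$, which proves (10).

Whether or not $\tau=0$, we obtain
$$\Pr[\Pi\xi=0,\ \langle a,\xi\rangle\ge\tau]\ge(0.4-o(1))Z.$$
On this event a critical inequality is violated. Finally, $\Pr[\Pi\xi=0]=(1+o(1))Z$ for balanced $y$. ∎

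### 4.4 Moving the Midpoint

By Lemma 3, a critical inequality confines the solutions near $y$ to a part of the fiber. They are therefore denser in some of the smaller fibers belonging to $(J,j)$. To repeat the argument, we need new midpoints inside those fibers.

Let $(I,E)$ be a pair from Lemma 1 and let $q\in[q_0/2,q_0]$. Put $q'=q/H$, and define $q''$ by
$$q=q'(1-q'')+q''(1-q').$$
Then $(1-1/H)q\le q''\le q$. Obtain $z$ from $y$ by flipping the coordinates in $I$ with probability $q'$, and obtain $x$ from $z$ by flipping them with probability $q''$. Then $x$ is the $q$-perturbation of $y$.

**Lemma 4.** *There is a function $w:E\to[0,e^{H^2}]$ such that, for all balanced $y$ and all $\phi:C\to[0,1]$,*
$$\mathbb E\big[w(\Pi(z-y))\,\mathbf 1[\Pi x=\Pi z]\,\phi(x)\big]=(1+o(1))\,\mathbb E\,\phi(x)\pm e^{-\Omega(H)}.$$

*Proof.* Condition on $x$. Let $D=\{i:x_i\ne y_i\}$ and $v=\Pi(x-y)$. The coordinates of $z-y$ are independent. They are nonzero with probability
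$$p_1=\frac{q'(1-q'')}{q}\ \text{ on }D,\qquad p_0=\frac{q'q''}{1-q}\ \text{ on }I\setminus D.$$
Their projected mean is $\mu=(p_1-p_0)v-2p_0\Pi y$. Put $\sigma^2=qp_1(1-p_1)=(1-o(1))q/H$, and note that $p_0=O(q\sigma^2)$.

We check the hypotheses of Lemma 2 for most $x$. For a unit vector $u\in E$, the sum $\sum_{i\in D}u_i^2$ has mean $q$, variance at most $q\eta$, and terms at most $\eta$. By Bernstein's inequality, it deviates from $q$ by more than $H^{-9}q/4$ with probability $e^{-\Omega(H^8)}$. A $\frac14$-net of size $9^d$ controls all unit vectors at the cost of a factor $2$. This gives (a).

For far $\theta$, regularity gives
$$\mathbb E_x\exp\Big(-p_1\sum_{i\in D}\|\theta_i\|^2\Big)\le e^{-qp_1R^2/2}=e^{-\Omega(H^7)}.$$
By Markov's inequality, both (a) and (b) thus hold except with probability $e^{-\Omega(H^7)}$.

Define $w(v)=0$ if $|v|^2>qH$, and otherwise
$$w(v)=\exp\Big(\frac{(1-p_1+p_0)^2|v|^2}{2\sigma^2}\Big)\Big/Z(\sigma^2)\le e^{H^2}.$$
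Suppose that (a) and (b) hold and that $|v|^2\le qH$. The term $2p_0\Pi y$ changes $|v-\mu|^2/\sigma^2$ by only $o(1)$. Hence Lemma 2 yields
$$w(v)\Pr[\Pi z=\Pi x\mid x]=1+o(1).$$
Multiply by $\phi(x)$ and average over $x$. By (8) and the bound on $w$, the remaining points $x$ contribute $e^{-\Omega(H)}$ to either side. ∎

**Proposition 4.** *For some $J$, the points of $C$ at which no inequality is critical have density at least $e^{-H^3}$.*

*Proof.* Suppose not. For the $q$-perturbation $x$ of $y$ on $I_J$, let
$$\rho_{J,q}(y)=\Pr[x\in X\mid x-y\perp E_J].$$
For $t=0,\dots,4K$, we construct a sequence $J$ of length $t$ and a rate $q\in[(1-1/H)^tq_0,\,q_0]$ such that
$$\rho_{J,q}\ge\rho_t:=1.4^t\,e^{-K}/4\quad\text{on a set }Y_t\text{ of density at least }e^{-2(t+1)H^2}.$$
All these rates exceed $q_0/2$. Since $\rho_{4K}>1$, this is a contradiction.

For $t=0$, take the empty sequence and $q=q_0$. The mean of $\rho_{J,q}$ is the density of $X$, so we obtain a set $Y_0$ of density at least $e^{-K}/4$.

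Now let $t<4K$. Remove the following points from $Y_t$:

* those at which no inequality is critical;
* those that are exceptional in Lemma 3 for some $j$;
* those that are unbalanced for $E_J$ or for some $E_{(J,j)}$.

Their total density is at most $2e^{-H^3}$, so at least half of $Y_t$ remains. Hence a single inequality $j$ is critical on a remaining set $Y$ with $|Y|\ge|Y_t|/(2m)$. Let $I,\Pi$ belong to $J$, and let $I',\Pi'$ belong to $J'=(J,j)$.

Fix $y\in Y$. First flip the coordinates in $I\setminus I'$ with probability $q$. Then generate $z$ and $x$ by the two steps above, on $I'$. Altogether, $x$ is the $q$-perturbation of $y$ on $I$. Put
$$P=\Pr[\Pi x=\Pi y]=e^{-o(H)},\qquad U=\{x'\in C:\ \Pi x'=\Pi y,\ \langle a_j,x'\rangle\le\beta_j\}.$$
Then $\Pr[x\in U\cap X]\ge\rho_tP$, while $\Pr[x\in U]\le2P/3$ by Lemma 3.

If $\Pi'x=\Pi'z$, then Lemma 1 shows that $x\in U$ if and only if $z\in U$. With $w$ from Lemma 4 for the pair belonging to $J'$, set
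$$W(z)=w(\Pi'(z-y))\,\mathbf 1_U(z)\,\Pr[\Pi'x=\Pi'z\mid z]\le e^{H^2}.$$
Apply Lemma 4 to $\mathbf 1_{U\cap X}$ and to $\mathbf 1_U$, conditionally on the flips in $I\setminus I'$. Its additive error is $o(\rho_tP)$, so
$$\mathbb E\big[W(z)\rho_{J',q''}(z)\big]\ge(1-o(1))\rho_tP,\qquad\mathbb E\,W(z)\le(2/3+o(1))P.$$

Let $Y_{t+1}=\{z:\rho_{J',q''}(z)\ge1.4\rho_t\}$. As $\rho_{J',q''}\le1$, we get
$$e^{H^2}\Pr[z\in Y_{t+1}]\ \ge\ \mathbb E\big[W(z)(\rho_{J',q''}(z)-1.4\rho_t)\big]\ \ge\ \big(\tfrac1{15}-o(1)\big)\rho_tP\ \ge\ e^{-H}.$$
This holds for every $y\in Y$. If $y$ is uniform on $C$, then so is $z$. Therefore
$$|Y_{t+1}|\ge e^{-H^2-H}|Y|\ge e^{-2H^2}|Y_t|.\qquad∎$$

### 4.5 Hitting Sets

**Theorem 1.** *There are an absolute constant $c$ and a deterministic algorithm that, given $n$, $m$ and $\varepsilon\in(0,1/2]$, lists an $(n,m,\varepsilon)$-hitting set in time $\exp(O(\log^c(nm/\varepsilon)))$.*

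*Proof.* Take $K=O(\log(nm/\varepsilon))$ as above, and output the set $S$ of Proposition 3 for $B=2H^{60}$.

Consider a system of density at least $\varepsilon$. Strengthen it by Proposition 1, and take $J$ from Proposition 4. Write $(I,E)=(I_J,E_J)$ and $d=\dim E$.

The lattice $\Pi\mathbb Z^I$ is dual to $M$, so it has determinant $1/\det E$. It is generated by vectors of length at most $1$, so its Voronoi cell lies in a ball of radius $d$. Comparing volumes, we see that $\Pi$ takes at most
$$\det E\cdot(2\sqrt n+2d)^d=e^{O(H)}$$
values on $C$. Hence some fiber $L$ contains a set of density at least $e^{-2H^3}$ in $C$ on which no inequality is critical.

On $L$, the term $\langle u_j,x\rangle$ from (9) is constant, and we move it to the right-hand side. The vector $f_j$ has at most $H^{60}+H^{39}\le B$ nonzero entries.

If $r_j\ne0$, divide the inequality by $|r_j|$. The points at which it is not critical then have slack at least $H^{-18}\ge1/B$. If $r_j=0$, increase the right-hand side slightly without admitting a new point of $C$, and scale the inequality until the slack is at least $1/B$.

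Proposition 3 now yields a solution in $S$. ∎

**Corollary 1.** *If $m$ and $1/\varepsilon$ are quasi-polynomial in $n$, then a solution of a binary program with $m$ inequalities and density at least $\varepsilon$ can be found deterministically in quasi-polynomial time. The algorithm accesses the program only through nonadaptive feasibility tests.* ∎

Since the coefficients are unrestricted, the theorem also covers bounded integer variables and disjunctions.

**Corollary 2.** *In time $\exp(\log^{O(1)}(nmst/\varepsilon))$ one can list a subset of $\{0,\dots,2^t-1\}^n$ that meets every union of $s$ polyhedra, each given by $m$ inequalities, which contains an $\varepsilon$ fraction of this grid.*

*Proof.* One of the polyhedra contains an $\varepsilon/s$ fraction of the grid. Substitute binary expansions for the variables and use an $(nt,m,\varepsilon/s)$-hitting set. ∎

## 5 The Role of One-Sidedness

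Proposition 4 finds solutions with slack, but they may form only a tiny part of $X$. This suffices for hitting $X$ and gives no accurate estimate of its density. Moreover, the exponent $c$ resulting from our choices is very large, and we have not tried to reduce it. The following questions remain:

1. Is there a multiset, computable in time $\exp(\log^{O(1)}(nm/\varepsilon))$, that approximates the density of every system of $m$ inequalities within $\varepsilon$?
2. Can Proposition 4 be strengthened so that almost every point of $X$ has no critical inequality with respect to some short sequence $J$, which may depend on the point?
3. Can hitting sets of size polynomial in $n$, $m$ and $1/\varepsilon$ be constructed in polynomial time?
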